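# A Kernel with a Subquadratic Number of Vertices for Block Graph Vertex Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Block Graph Vertex Deletion asks whether at most $k$ vertices can be removed from a graph so that every 2-connected subgraph of the rest lies in a clique. Agrawal, Kolay, Lokshtanov and Saurabh gave a kernel with $O(k^4)$ vertices and an algorithm running in time $4^kn^{O(1)}$. We give a deterministic kernel with $k^{5/3}\log^{O(1)}k$ vertices. The same bound follows for Feedback Vertex Set, whose known kernels have a quadratic number of vertices. We also obtain a kernel with $O(k^2)$ vertices that does not increase the parameter, a kernel of essentially optimal bit size $k^2\log^{O(1)}k$, and a randomized algorithm running in time $3^kn^{O(1)}$. The main kernel comes from a procedure that verifies a solution while reading only a small part of the instance. The unread part is checked by clauses with two literals, which cost edges but no vertices.

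## 1 Introduction

A vertex deletion problem asks whether a graph is within $k$ vertex deletions of a fixed graph class. It is NP-hard for every non-trivial hereditary class [18]. Parameterized complexity offers two ways to exploit a small value of $k$. An *FPT algorithm* solves the problem in time $f(k)n^{O(1)}$. A *kernel* turns the input, in polynomial time, into an equivalent instance whose size depends only on $k$.

For deletion to forests, that is, Feedback Vertex Set (FVS), Thomassé [21] gave a kernel with $4k^2$ vertices and Iwata [15] one with $2k^2+k$ vertices. Dell and van Melkebeek [10] showed that FVS cannot be compressed to $O(k^{2-\varepsilon})$ bits unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. This leaves room for a kernel with $O(k^{2-\varepsilon})$ vertices, but to our knowledge none was known.

We study a generalization of FVS. A *block graph* is a graph in which every maximal 2-connected subgraph is complete. Forests are exactly the triangle-free block graphs.

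> **Block Graph Vertex Deletion (BGVD)**  **Parameter:** $k$
>
> **Input:** A graph $G$ and a positive integer $k$.
>
> **Question:** Is $G-S$ a block graph for some set $S$ of at most $k$ vertices?

Kim and Kwon [16] solved BGVD in time $O^*(10^k)$ and gave a kernel with $O(k^9)$ vertices, later reduced to $O(k^6)$. Agrawal, Kolay, Lokshtanov and Saurabh [1] obtained $O^*(4^k)$ and $O(k^4)$, which are the best bounds we know of. Kernels with $O(k^2)$ vertices are known when the cliques must have bounded size [5], and for edge deletion and editing [11]. Assuming the counting algorithms from the recently announced refutations of the Exponential Time Hypothesis, FVS and some of its variants can be solved in time $O^*(2^{o(k)})$ [17, 22]. We know of no such result for BGVD, and we do not use that assumption.

**Our Results and Methods.** We write $\tilde O(f)$ for $O(f\log^{O(1)}f)$. Our main result is the following.

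**Theorem 1.** *BGVD has a deterministic kernel with $\tilde O(k^{5/3})$ vertices. So does FVS.*

This kernel may have more than $k^2$ edges, and its parameter may be as large as $\tilde O(k^{5/3})$. The next theorem controls each of these quantities separately.

**Theorem 2.** *BGVD has deterministic kernels with*

1. *$O(k^2)$ vertices and parameter at most $k$;*
2. *$\tilde O(k^2)$ vertices and edges.*

*It has no kernel of $O(k^{2-\varepsilon})$ bits for any $\varepsilon>0$, unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$.*

We also improve the running time, at the price of randomization.

**Theorem 3.** *BGVD has a randomized algorithm that runs in time $O^*(3^k)$, has no false positives, and errs with probability at most $1/3$.*

The kernels start from the approximation algorithm of [1] and from variants of the reduction rules in [1, 16, 21]. A twin rule whose threshold depends on the block gives $O(k^2)$ vertices.

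To go lower, we encode the instance as a formula with few variables and translate the formula back. Sheng and Xiao [19] used this strategy for $d$-Hitting Set with $d\ge3$, where the parameter also grows. There, clauses of width $d$ need no new elements. Here only clauses of width two are free, and the forbidden subgraphs have unbounded size. We therefore cut the instance into pages of about $k^{1/3}$ words. We show that a solution can be verified by reading about $k^{4/3}$ pages and leaving the others to clauses of width two.

Theorem 3 matches the Cut&Count bound for FVS [9]. Its proof uses the algebraic independence test behind extensor coding and determinantal sieving [6, 12].

## 2 Preliminaries

The notation $O^*$ hides factors polynomial in the input size.

**Graphs.** All graphs are finite and simple. An *obstruction* is an induced diamond ($K_4-e$) or an induced cycle of length at least four. Block graphs are exactly the graphs without obstructions (see [1, 16]). The *blocks* of a block graph are its maximal cliques, including isolated vertices. Every cycle lies in one block, and a vertex outside a block has at most one neighbour in it. A *port* is a single vertex or a block.

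**Observation 1.**

(a) *Adding all edges between ports $P,Q$ in different components of a block graph gives a block graph. Its blocks are $P\cup Q$ and the old blocks other than $P,Q$.*

(b) *Adding a vertex $a$ to a connected block graph gives a block graph if and only if $N(a)$ is empty or a port.*

(c) *Subdividing an edge that lies in no triangle does not affect whether a graph is a block graph.*

*Proof.* In (a), every cycle using a new edge lies in $P\cup Q$. This also gives sufficiency in (b). For necessity, any two neighbours of $a$ lie on a common cycle, so $N(a)$ is a clique. If it has at least two vertices and is not maximal, there is a diamond. In (c), either graph is a block graph exactly when the edge is a bridge whose removal leaves a block graph. ∎

The *block forest* $F$ of a block graph $H$ is the incidence graph between all vertices and all blocks of $H$. We call its elements *nodes*, and root each tree at a block. Every vertex has a parent block, and every block $B$ has a nonempty set $\operatorname{ch}(B)$ of children. A clique meets $\operatorname{ch}(B)$ for at most two blocks $B$.

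We write $F_z$ for the subtree rooted at $z$ and $V_z$ for the set of vertices of $H$ in it. For $S\subseteq V(H)$, the components of $H-S$ are the nonempty vertex sets of the components of $F-S$.

**Kernelization.** A kernel maps $(G,k)$ in polynomial time to an equivalent instance $(G',k')$ of the same problem, with $|G'|$ and $k'$ bounded by a function of $k$. We use four known results.

**Proposition 1 ([1]).** *BGVD has a polynomial-time factor four approximation algorithm.*

**Proposition 2 (Expansion Lemma [8, 21]).** *Consider a bipartite graph with nonempty sides $W,\mathcal C$, where $|\mathcal C|\ge2|W|$ and $\mathcal C$ has no isolated vertex. In polynomial time one can find nonempty $W'\subseteq W$ and $\mathcal C'\subseteq\mathcal C$ with $N(\mathcal C')\subseteq W'$, and assign to each $w\in W'$ two neighbours in $\mathcal C'$ so that none is assigned twice.*

**Proposition 3 ([7, 13]).** *Fix a nondeterministic RAM program with words of logarithmic length. Given $m\le t$, one can construct in time $t^{O(1)}$ a 3-CNF formula of size $\tilde O(t)$ with $m$ distinguished variables. An assignment to these variables extends to a satisfying assignment if and only if the program accepts it within $t$ steps.*

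**Proposition 4 ([20]; see [2, Theorem 3.8]).** *For $1\le s\le2^m$ one can construct in time $2^{O(m)}$ a bipartite graph with $2^m$ left vertices, left degree $d=m^{O(1)}$, and $M=\Omega(sd/m^3)$ right vertices, in which any $s$ left vertices have at least $M/2$ neighbours.*

## 3 FPT Algorithm for Block Graph Vertex Deletion

We first describe how two block graphs can be joined. Let $X,Y$ be disjoint sets, each inducing a block graph. A *junction* is a pair $(P,Q)$, where $P$ is a port of $G[X]$, $Q$ is a port of $G[Y]$, and all edges between $P$ and $Q$ are present.

**Lemma 1.** *$G[X\cup Y]$ is a block graph if and only if the edges between $X$ and $Y$ can be partitioned into junctions so that*

(i) *no port with at least two vertices is used twice, and*

(ii) *the multigraph on the components of $G[X]$ and $G[Y]$, with one edge per junction, is a forest.*

*Proof.* If $G[X\cup Y]$ is a block graph, take $(B\cap X,B\cap Y)$ for each block $B$ meeting both sets. Two blocks share at most one vertex, which gives (i). A cycle in the multigraph would give a cycle of $G[X\cup Y]$ with edges from two blocks, so (ii) holds. For the converse, add the junctions one at a time using Observation 1(a). ∎

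**Lemma 2.** *Suppose that $G[X]$ and $H=G-X$ are block graphs. A largest $Y\subseteq V(H)$ such that $G[X\cup Y]$ is a block graph can be found in time $O^*(2^{|X|})$, with error probability at most $4^{-n}$.*

*Proof.* Assume $X\ne\emptyset$. Take a symbol $e_h$ for each component $h$ of $G[X]$, and a separate symbol $e_P$ for each block $P$ of $G[X]$ with $|P|\ge2$. There are at most $|X|$ symbols. Let $R$ be the polynomial ring in these symbols over a field of characteristic two, modulo their squares. A product of linear forms is nonzero in $R$ exactly when the forms are linearly independent, because its coefficients are the maximal minors of their coefficient matrix.

For a port $P$ of $G[X]$, let $c(P)$ be its component, and put $e_P=1$ if $|P|=1$. With an indeterminate $t$, define
$$\varphi_h(\emptyset)=1,\qquad \varphi_h(P)=\begin{cases}e_P\,t&\text{if }c(P)=h,\\ e_P\,(e_h+e_{c(P)})&\text{otherwise.}\end{cases}$$
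For $v\in V(H)$, let $\mathcal P(v)$ be the set of components of $G[N(v)\cap X]$.

We define polynomials bottom-up on the block forest $F$ of $H$. Below, $P$ is a port of $G[X]$ or $\emptyset$. The symbol $y$ and all symbols $r,r'$ are distinct indeterminates, and $[t^i]$ extracts a coefficient. For a block $B$, put
$$f_B^{h,P}=r_{B,h,P}\,\varphi_h(P)\prod_{v\in\operatorname{ch}(B)}(f_v+f_v^{h,P}),\qquad f_B=\sum_{h,P}\big([t^0]+[t^1]\big)f_B^{h,P}.$$
For a vertex $v$, let $B$ range over its children and $Q$ over $\mathcal P(v)\setminus\{P\}$, and put
$$f_v=\prod_Bf_B,\qquad f_v^{h,P}=y\,r_v\det\begin{pmatrix}\operatorname{diag}(\varphi_h(Q))_Q&(f_B^{h,Q})_{Q,B}\\ (r'_{B,Q})_{B,Q}&\operatorname{diag}(f_B^{h,\emptyset})_B\end{pmatrix}.$$
We instead put $f_v^{h,P}=0$ if some member of $\mathcal P(v)$ is not a port or if $P\notin\mathcal P(v)\cup\{\emptyset\}$. Let $f$ be the product of $f_B$ over all roots $B$.

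Expand $f$, keeping the factors from $R$ intact. A term chooses a set $Y$, recorded by the $r_v$, and a pair $(h,P)$ for each block. In the determinant at $v\in Y$, it matches some of the ports $Q$ to distinct child blocks. It completes the permutation by a bijection recorded by the $r'_{B,Q}$. Distinct terms thus have distinct monomials in $r,r'$ and cannot cancel.

Each block $B$ with $P\ne\emptyset$ and $B\cap Y\ne\emptyset$ gives a junction $(P,B\cap Y)$. Each unmatched port $Q$ at $v$ gives a junction $(Q,\{v\})$. These junctions partition the edges between $X$ and $Y$, and satisfy (i) on the side of $Y$. In a component of $F-(V(H)\setminus Y)$ all nodes use the same $h$, its *home*. The extraction of $[t^0]+[t^1]$ allows at most one junction from a component to its home.

If the term is nonzero, its linear forms are independent. Independence of the $e_P$ gives (i). Independence of the forms $e_h+e_{c(P)}$ says that the edges $h\,c(P)$ form a forest. This multigraph arises from the one in (ii) by joining each component of $H[Y]$ to its home, if not already joined, and contracting these edges. Hence (ii) holds, and $G[X\cup Y]$ is a block graph.

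Conversely, let $G[X\cup Y]$ be a block graph and take the junctions from the proof of Lemma 1. The ports joined to $v\in Y$ are exactly the members of $\mathcal P(v)$. Assign $P$ to $B$ for each junction $(P,B\cap Y)$ with $|B\cap Y|\ge2$, and assign $\emptyset$ to the other blocks. Give each component a home to which it is joined, or any home if it has no junction. This yields a nonzero term.

So $[y^j]f\ne0$ exactly when a feasible $Y$ of size $j$ exists. We test this by substituting random elements of a field of size $2^{\Theta(n)}$ for $r,r'$ and applying the Schwartz–Zippel lemma. Using division-free determinants [3], the evaluation takes polynomially many operations in $R$. Each costs $O^*(2^{|X|})$ by fast subset convolution [4]. To find $Y$, go through the vertices and set $r_v=0$ whenever $[y^j]f$ remains nonzero. ∎

*Proof (of Theorem 3).* By iterative compression [8], it suffices to solve the problem given a solution $A$ of size $k+1$. For each $X\subseteq A$ inducing a block graph, delete $A\setminus X$ and apply Lemma 2. The total time is $O^*(\sum_X2^{|X|})=O^*(3^k)$. Repetition makes the total error at most $1/3$, and we check the final solution before accepting. ∎

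## 4 A Quadratic Kernel

By Proposition 1, we either reject or find a set $A$ with $|A|\le4k$ such that $H=G-A$ is a block graph. Let $F$ be the block forest of $H$.

We keep $k$ fixed and maintain a budget $\ell\le k$ and a set of *pairs* of vertices, each pair meeting $A$. A *solution* is a set $S$ of at most $\ell$ vertices that meets every pair and leaves a block graph. Initially $\ell=k$ and there are no pairs. We reject if $\ell<0$.

### 4.1 Reduction Rules

**Lemma 3.** *For $a\in A$, one can find in polynomial time either $k+1$ obstructions that pairwise meet exactly in $a$, or at most $3k$ vertices of $H$ that hit all obstructions of $G[V(H)\cup\{a\}]$.*

*Proof.* Every obstruction $O$ of this graph contains $a$, and $O-a$ is connected. Start with $R=\emptyset$. While possible, choose a deepest node $z$ such that $G[(V_z\setminus R)\cup\{a\}]$ contains an obstruction $O$. If $z$ is a vertex, add it to $R$. Otherwise add $O\cap\operatorname{ch}(z)$, which has at most three vertices.

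Every vertex of $O-a$ lies in $V_y$ for a vertex $y$ just added. Indeed, if $z$ is a block, then $O-a$ meets the subtrees of at least two children. Being connected, it contains each child whose subtree it meets.

A later obstruction $O'$ avoids $y$. If it met $V_y$, then $O'-a$ would lie in the subtree of one child of $y$, contrary to the choice of $z$. So the chosen obstructions pairwise meet only in $a$. We stop after at most $k+1$ rounds. ∎

We always apply the first applicable rule.

**Reduction Rule 1.** If Lemma 3 finds $k+1$ obstructions at $a\in A$, or $a\in A$ is in more than $k$ pairs, delete $a$ and its pairs and decrease $\ell$ by one.

Otherwise, let $R_a$ consist of the set from Lemma 3 and the vertices of $H$ paired with $a$. Put $W_a=R_a\cup(A\setminus\{a\})$. Then $|R_a|\le4k$, $|W_a|\le8k$, and $G-W_a$ is a block graph.

Let $\mathcal C_a$ be the set of components of $H-R_a$ that contain a neighbour of $a$. Such a component *touches* $w\in W_a$ if one of its vertices is adjacent to $w$ or paired with $w$.

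**Reduction Rule 2.** Suppose $|\mathcal C_a|>16k$. If some $C\in\mathcal C_a$ touches nothing, put $\mathcal C'=\{C\}$ and $W'=\emptyset$. Otherwise obtain $\mathcal C',W'$ from Proposition 2, applied to the touching relation. Delete all edges between $a$ and $\mathcal C'$, and add the pairs $\{a,w\}$ for $w\in W'$.

For a block $B$ of $H$, let $A_B$ be the set of vertices of $A$ with at least two neighbours in $B$.

**Reduction Rule 3.** Let $T\subseteq B$ consist of unpaired vertices that have the same closed neighbourhood in $G$, contained in $B\cup A_B$. If $|T|>2|A_B|$, delete one vertex $t\in T$.

**Reduction Rule 4.** If $v_1v_2v_3v_4$ is a path in $H$, and $v_2,v_3$ are unpaired and have degree two in $G$, contract $v_2v_3$.

**Lemma 4.** *Reduction Rules 1–4 are safe and can be applied exhaustively in polynomial time.*

*Proof.* Each rule takes polynomial time and decreases $|V(G)|+|E(G)|$. In Rule 1, every solution contains $a$.

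*Rule 2.* Let $G'$ be the new graph and $L=\bigcup\mathcal C'$. If $a\in S$, then $G-S=G'-S$. If $a\notin S$ and $W'\subseteq S$, then $L\setminus S$ is attached to the rest only through $a$. Since $G[L\cup\{a\}]$ is a block graph, each of $G-S$ and $G'-S$ is then a block graph exactly when $G-S-L$ is. So every new solution is an old one.

It remains to consider an old solution $S$ with $a\notin S$. For $w\in W'\setminus S$, the set $S$ meets one of the two components assigned to $w$. Otherwise neither contains a vertex paired with $w$, so both are adjacent to $a$ and $w$, and $G-S$ has a cycle that is not a clique. Hence $(S\setminus L)\cup W'$ is no larger than $S$. It meets every pair, since a pair meeting $L$ has its other vertex in $W'$. By the preceding paragraph it is a new solution.

*Rule 3.* One direction is immediate. For the other, let $S$ be a solution for $G-t$.

If $|S\cap T|\ge|A_B|$, put $S'=(S\setminus T)\cup A_B$. An obstruction in $G-S'$ must contain some $u\in T$, all of whose remaining neighbours lie in the clique $B$. It is therefore a diamond in which $u$ has degree two. Its other vertex of degree two lies outside $B$ and has two neighbours in $B$. No such vertex remains, so $S'$ is a solution for $G$.

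If $|S\cap T|<|A_B|$, at least two vertices of $T\setminus\{t\}$ lie outside $S$. An obstruction contains at most two vertices of $T$. Thus in any obstruction of $G-S$ we could replace $t$ by a twin, and so $S$ is a solution for $G$.

*Rule 4.* The vertices $v_1,v_4$ are nonadjacent, as $H$ has no induced 4-cycle. Deleting the contracted vertex corresponds to deleting one of $v_2,v_3$, which leaves the other with degree at most one. Keeping it corresponds to keeping both, by Observation 1(c). The same observation shows that $H$ remains a block graph. ∎

### 4.2 Bounding the size of the block forest

From now on no rule applies. A vertex $a\in A$ *sees* a block $B$ if it has a neighbour in $\operatorname{ch}(B)$. Its *minority* in $B$ is the set of its neighbours in $\operatorname{ch}(B)$ if these form at most half of $\operatorname{ch}(B)$. Otherwise it is the set of its non-neighbours in $\operatorname{ch}(B)$.

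For each block $B$ that it sees, $a$ *marks* the node $B$, the parent of $B$ if there is one, and its minority in $B$. Two children of a block that are not marked by $a$ have the same adjacency to $a$.

**Lemma 5.** *Each $a\in A$ marks $O(k)$ nodes, and $F$ has $O(k^2)$ nodes.*

*Proof.* By Observation 1(b) and Rule 2, the neighbours of $a$ in $H$ lie in $R_a$ and in at most $16k$ cliques. So $a$ sees at most $36k$ blocks. If $a$ has two neighbours in $\operatorname{ch}(B)\setminus R_a$, it is adjacent to this whole set, since $G-W_a$ has no diamond. In all cases, its minority in $B$ has at most $|\operatorname{ch}(B)\cap R_a|+1$ vertices. This proves the first claim. Since every vertex of $A_B$ sees $B$, we also have $\sum_B|A_B|=O(k^2)$.

Call a node *special* if it is marked or paired. There are $O(k^2)$ special nodes. The non-special childless children of a block $B$ have the same closed neighbourhood. By Rule 3 there are at most $\max\{1,2|A_B|\}$ of them, and there are none if $B$ is unmarked. Thus $F$ has $O(k^2)$ childless nodes. It therefore has $O(k^2)$ roots and $O(k^2)$ nodes with several children.

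The remaining non-special nodes form $O(k^2)$ paths. Such a path on six nodes would contain consecutive nodes $B_1,v_2,B_2,v_3,B_3$, and Rule 4 would apply to $v_2,v_3$. So each path has at most five nodes. ∎

*Proof (of Theorem 2, part 1).* Replace each pair $\{a,w\}$ by two new nonadjacent vertices, both adjacent to $a$ and $w$. The four vertices form an obstruction. Once $a$ or $w$ is deleted, the new vertices have degree at most one, so a solution using a new vertex may use $a$ instead. The resulting instance, with parameter $\ell$, is equivalent and has $O(k^2)$ vertices. ∎

## 5 Encoding a Verifier as a Graph

A *verifier* is a fixed nondeterministic RAM program with three resources:

- an *advice* string, which is its input;
- a list of *pages* of $w$ bits each, which it can read by number;
- a set of *flags*, which it can raise, with a symmetric *conflict* relation between distinct flags.

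A run is *legal* if it accepts and no two raised flags conflict. The program does not inspect the conflict relation.

The next lemma charges for the number of pages and for the bits actually read. It does not charge for unread bits or for conflicts. Pages are routed as in a batch code [14], using expanders built from dispersers as in [2].

**Lemma 6.** *Suppose that the advice length, the number of pages and the number of flags are at most $\tau$, and that $qw\le\tau$. In time $\tau^{O(1)}$ one can construct a graph $G'$ with $\tilde O(\tau)$ vertices and an integer $k'\le|V(G')|$ such that the following are equivalent:*

1. *There is a legal run with at most $\tau$ steps and at most $q$ page reads.*
2. *Deleting at most $k'$ vertices from $G'$ leaves a forest.*
3. *Deleting at most $k'$ vertices from $G'$ leaves a block graph.*

*If there are no pages and no flags, then $G'$ has $\tilde O(\tau)$ edges.*

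*Proof.* **Routing.** Put $m=\lceil\log_2\tau\rceil$. For each power of two $s\le q$, take the graph of Proposition 4 with the pages among its left vertices. Replace each right vertex by $\lceil4s/M\rceil=O(m^3)$ copies. Any $s$ pages now have at least $2s$ neighbours. Since $M\le2sd$, there are $s\,m^{O(1)}$ right vertices.

Take the union of these graphs with disjoint right sides, and call the right vertices *buffers*. There are $q\,m^{O(1)}$ buffers, and each page has degree $m^{O(1)}$. By Hall's theorem, any set of at most $q$ pages can be matched to distinct buffers.

**The formula.** Introduce a variable for each flag, $w$ variables for each buffer, and a selector variable for each edge between a page and a buffer. Add *binary clauses* saying that conflicting flags are not both true. Add further binary clauses saying that a true selector forces each bit of its buffer to equal the corresponding bit of its page.

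Modify the program so that its input also contains the routing graph and the values of all these variables. To raise a flag, it checks that the variable is true. To read a page, it finds a true selector at that page and copies the buffer. It rejects if a check fails or if it exceeds the bound on steps or reads.

This program has input length and running time $\tilde O(\tau)$. Apply Proposition 3, and fix the advice and the routing graph by unit clauses. We get $\tilde O(\tau)$ variables and $\tilde O(\tau)$ *ternary clauses*, padded to three literals by repetition. Together with the binary clauses, they are satisfiable exactly when statement 1 holds.

**The graph.** As in the usual reduction to Vertex Cover, build a graph $J$ whose vertex set is partitioned into *parts*. Each variable gives a part consisting of its two literals, joined by an edge. Each ternary clause gives a triangle, each corner of which is adjacent to the negation of its literal. Each binary clause gives only an edge between the negations of its literals. The formula is satisfiable exactly when $J$ has an independent set meeting every part.

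To obtain $G'$, add a vertex $\rho$ and join it to each vertex of $J$ by a new path of length two. For each edge inside a part, also join its ends by a new path of length three. Let $k'$ be $|V(J)|$ minus the number of parts.

If $I$ is an independent set meeting every part, then deleting $V(J)\setminus I$ leaves a forest. So 1 implies 2, and clearly 2 implies 3.

Suppose that $|S|\le k'$ and $G'-S$ is a block graph. The induced 4-cycles force $|P|-1$ deletions in each part $P$ together with its paths of length three. This uses the whole budget, so $S$ avoids $\rho$ and its neighbours. Each edge of $J$ lies on an induced 5-cycle through $\rho$, so $S$ contains one of its ends. Thus $V(J)\setminus S$ is independent and has at least as many vertices as there are parts. As the parts are cliques, it meets all of them. ∎

## 6 A Subquadratic Kernel

We design a verifier for the reduced instance of Section 4, with its pairs. Put $g=\lceil k^{1/3}\rceil$, so that both $k^2/g$ and $kg^2$ are $O(k^{5/3})$.

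The verifier guesses a set $S$ of at most $\ell$ vertices, puts $X=A\setminus S$, and raises a flag $x_a$ for each $a\in X$. It then runs a constant number of *tests*, which share no flags other than the $x_a$. A test for a statement has a legal run exactly when the statement is true.

A test is *cheap* if its advice length, running time, number of flags and number of pages are $\tilde O(k^{5/3})$, its pages have $O(g)$ words, and it reads $\tilde O(kg)$ pages. Runs that exceed these bounds reject. The advice, pages and conflicts are computed from the instance in polynomial time and do not depend on any guess. Any table of $\tilde O(k^2)$ words can be stored in the pages.

### 6.1 Three cheap tests

Consider a rooted forest $F^*$ with $O(k^2)$ nodes, on which *tokens* are placed. Each token has an *owner* in $A$ and a *colour*, which is a positive integer of $O(\log k)$ bits. Each $a\in A$ owns $O(k)$ tokens. A token is *live* if its owner lies in $X$.

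**Lemma 7.** *For guessed disjoint node sets $D_0,D_1$ of size $O(k)$, the following statement has a cheap test.*

$(*)$ *In each component of $F^*-(D_0\cup D_1)$ all live tokens have the same colour, and there are none if the component is adjacent to $D_1$.*

*Proof.* Put $D^*=D_0\cup D_1$. Give each node weight one plus its number of tokens. Going bottom-up, put a node in a set $Z$ and cut off its remaining subtree whenever that subtree has weight more than $g$. Then $|Z|=O(k^2/g)$. The components of $F^*-Z$, called *pieces*, have weight at most $g$.

A piece is *inner* if it contains the parent of a node of $Z$, and *outer* otherwise. There are at most $|Z|$ inner pieces. Pack the outer pieces below each $z\in Z$ into *bundles* of weight at most $2g$, all but one of weight at least $g$. Do the same with the outer pieces that have no parent.

The nodes of $Z$, the inner pieces and the bundles are the *cells*. There are $O(k^2/g)$ cells, and the advice records how they are attached to each other. Each inner piece and each bundle is stored on a page with its tokens. A table gives the cell and the piece of each node.

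*Step 1.* We check that in each outer piece disjoint from $D^*$ all live tokens have the same colour. This is necessary for $(*)$.

For each $a\in A$, divide its tokens in outer pieces into $O(k/g)$ *sheets* of at most $g$ tokens. Each sheet $\sigma$ has a page listing the colours and pieces of its tokens, and it has a flag. This flag conflicts with $x_b$ whenever $b$ owns a token that lies in the same piece as a token of $\sigma$ and differs from it in colour.

For each sheet owned by a vertex of $X$, the verifier either raises its flag or reads it. It rejects if two tokens it has read have different colours and lie in the same piece disjoint from $D^*$.

If two live tokens violate the condition, neither of their sheets can have its flag raised in a legal run. So both are read, and the verifier rejects. If the condition holds, it suffices to read the sheets that have a token in a piece meeting $D^*$. There are at most $g|D^*|=O(kg)$ such sheets, and sorting their tokens takes time $\tilde O(kg^2)$.

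*Step 2.* The verifier reads the $O(k)$ inner pieces and bundles that meet $D^*$. It discards every unread bundle whose parent is absent or lies in $D_0$. The pieces of such a bundle are components not adjacent to $D_1$, and Step 1 has checked them.

The rest of $F^*-D^*$ consists of $O(kg)$ explicitly known nodes and $O(k^2/g)$ unread cells. Each unread cell lies in a single component, unless it is a bundle with parent in $D_1$. Such a bundle must have no live token, so we treat it as one component adjacent to $D_1$.

The verifier computes the components and guesses a colour for each, using $0$ for those adjacent to $D_1$. It checks directly that live tokens on known nodes have the guessed colour.

For each cell $c$, bit position $j$ and bit $b$ there is a flag $(c,j,b)$. It conflicts with $x_a$ if $a$ owns a token in $c$ whose colour has $j$th bit different from $b$. For each remaining unread cell $c$ with guessed colour $\lambda$, the verifier raises $(c,j,\lambda_j)$ for all $j$. This is legal exactly when every live token in $c$ has colour $\lambda$. ∎

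Order $V(H)$ so that each set $\operatorname{ch}(B)$ is an interval. A *switch* of $a\in A$ is a gap between two consecutive vertices of which exactly one is adjacent to $a$. Every switch of $a$ borders a vertex marked by $a$ or the set of children of a block marked by $a$. By Lemma 5, $a$ has $O(k)$ switches.

**Lemma 8.** *Let $U\subseteq V(H)$ be a guessed set of size $O(k)$. For $a\in X$, let $N_a\subseteq U$ be given as a union of intervals of $U$, with $O(k)$ intervals over all $a$. The statement that $N(a)\cap U=N_a$ for all $a\in X$ has a cheap test.*

*Proof.* Cut $V(H)$ greedily into $O(k^2/g)$ intervals, called *slabs*, each having at most $g$ switches in its interior, counted over all $a\in A$. Separately, for each $a$, cut $V(H)$ at every $g$th switch of $a$ into $O(k/g)$ *segments* of $a$. All endpoints go in the advice. The neighbourhood of $a$ within one segment is stored on a page as a list of intervals.

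Each slab has a flag. A slab is *active* if it meets $U$, and the verifier raises the flags of all active slabs. Each segment $\sigma$ of $a$ has flags $\sigma^+$ and $\sigma^-$. The flag of a slab $I$ conflicts with $\sigma^+$ if $I\cap\sigma$ contains a non-neighbour of $a$. It conflicts with $\sigma^-$ if $I\cap\sigma$ contains a neighbour of $a$.

For each segment $\sigma$ of each $a\in X$, the verifier does one of three things:

- it raises $\sigma^+$ and concludes that $U\cap\sigma\subseteq N(a)$;
- it raises $\sigma^-$ and concludes that $U\cap\sigma\cap N(a)=\emptyset$;
- it reads the page of $\sigma$.

In a legal run the conclusions are correct. Using binary search in $U$, the verifier obtains $N(a)\cap U$ as a list of intervals and compares it with $N_a$. With $O(kg)$ reads this takes time $\tilde O(k^2/g+kg^2)$.

Suppose the statement is true. A segment $\sigma$ of $a$ need be read only if both its flags conflict with active slabs. We count these segments in two cases.

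First, $\sigma$ may meet an active slab with a switch of $a$ in its interior. A slab with $s\ge1$ such switches meets at most $2s$ segments of $a$. So this case covers at most $2g|U|$ segments in total.

Otherwise, every active slab meeting $\sigma$ lies inside $\sigma$ and consists only of neighbours or only of non-neighbours of $a$. Then $U\cap\sigma$ contains both a neighbour and a non-neighbour, so $\sigma$ contains an endpoint of an interval of $N_a$. This case covers $O(k)$ segments. ∎

**Lemma 9.** *For a guessed block graph $\Delta$ on $X$, given by its block forest, the statement $G[X]=\Delta$ has a cheap test.*

*Proof.* A *copy* is a family of flags $p_a,q_a$ for $a\in A$. In a *positive* copy, $p_a$ and $q_b$ conflict when $a,b$ are distinct and nonadjacent. In a *negative* copy, they conflict when $a,b$ are adjacent. By raising $p_a$ for $a\in X_1$ and $q_b$ for $b\in X_2$, the verifier checks that all edges, or no edges, between $X_1$ and $X_2$ are present. We provide $O(k/g)$ positive and $O(\log k)$ negative copies.

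The block sizes of $\Delta$ sum to at most $2|X|$. Each block with more than $g$ vertices is checked with its own positive copy. The other blocks have $O(kg)$ edges in total, which are looked up in the adjacency matrix of $G[A]$.

For the non-edges, let $\beta(v)$ be the parent block of $v$ in the forest of $\Delta$. Let $\pi(v)$ be the parent of $\beta(v)$, or a dummy name if there is none. Let $X_i$ contain the vertices whose number of vertex ancestors is $i$ modulo 3.

In $\Delta$, distinct $u,v\in X_i$ are adjacent exactly when $\beta(u)=\beta(v)$. Vertices $u\in X_i$ and $v\in X_{i+1}$ are adjacent exactly when $u=\pi(v)$. Writing names in binary, the non-edges of $\Delta$ are therefore exactly the pairs in the sets
$$\{u\in X_i:\beta(u)_j=b\}\times\{v\in X_i:\beta(v)_j\ne b\},$$
$$\{u\in X_i:u_j=b\}\times\{v\in X_{i+1}:\pi(v)_j\ne b\},$$
taken over all residues $i$, positions $j$ and bits $b$. Each set is checked with one negative copy. ∎

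### 6.2 Bounding the size of a certificate

We now place tokens on $F$. A node $z$ is *tame* for $a\in A$ if $G[V_z\cup\{a\}]$ is a block graph. Descendants of tame nodes are tame. Let $z$ be marked by $a$.

- If $z$ is tame for $a$, it gets one token owned by $a$, with colour $(a,z^*)$. Here $z^*$ is the highest ancestor of $z$, possibly $z$ itself, that is tame for $a$.
- Otherwise $z$ gets two tokens owned by $a$, with two new colours.

We number the colours by positive integers. A set $D$ of nodes of $F-S$ is a *guard* for $S$ if every component $K$ of $F-S$ satisfies the following:

- if $K$ meets $D$, all live tokens in $K$ lie on $D$;
- otherwise all live tokens in $K$ have the same colour.

This is exactly $(*)$ with $D_0=S\cap V(H)$ and $D_1=D$.

**Lemma 10.** *If $|S|\le k$ and $G-S$ is a block graph, then $S$ has a guard of size $O(k)$.*

*Proof.* Call a component of $F-S$ *busy* if it has live tokens of two colours. The nodes that carry live tokens in busy components form a guard $D$. We bound its size.

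A *contact* is a pair $(a,K)$ such that $a\in X$ has a neighbour in the component $K$. The bipartite graph of contacts is a forest, since a cycle in it would give a cycle of $G-S$ through two components of $H-S$. Hence the components with at least two contacts have at most $2|X|$ contacts in total.

At most $k$ components contain the parent of a vertex of $S$. Any other component $K$ is an entire subtree $F_B$, and $B$ is tame for every $a\in X$. So the tokens of one such $a$ in $K$ have the same colour. Moreover, if $a$ has a token in $K$, then it sees a block of $K$ and has a neighbour in $K$. Thus $K$ is busy only if it has at least two contacts. Altogether, busy components have at most $2|X|+k$ contacts.

Each node of $D$ is marked because some $a\in X$ sees a block $B$ in a busy component $K$. There are three cases.

*Case 1: at least a quarter of $\operatorname{ch}(B)$ lies in $S$.* There are at most $k$ such blocks, with at most $4k$ children in total. They account for at most $6k$ nodes.

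*Case 2: Case 1 fails and $a$ has no neighbour in $\operatorname{ch}(B)\setminus S$.* Then $B$ has a child in $S$. The minority of $a$ consists of its neighbours in $\operatorname{ch}(B)$, and these lie in $S$. Only $B$ and its parent contribute, giving at most $2k$ nodes in total.

*Case 3: Case 1 fails and $a$ has a neighbour in $\operatorname{ch}(B)\setminus S$.* Then $(a,K)$ is a contact. The neighbours of $a$ in $K$ form a clique, so each contact arises from at most two blocks $B$.

If $a$ has two neighbours in $\operatorname{ch}(B)\setminus S$, it is adjacent to this whole set, and its minority lies in $S$. If it has exactly one and $|\operatorname{ch}(B)|\ge4$, then it has fewer than $1+|\operatorname{ch}(B)|/4\le|\operatorname{ch}(B)|/2$ neighbours in $\operatorname{ch}(B)$. Its minority then has just one vertex outside $S$. In the remaining situation $|\operatorname{ch}(B)|\le3$. So each of the $O(k)$ pairs $(a,B)$ in this case contributes at most five nodes. ∎

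Let $S$ be any vertex set and $D$ a guard for it. For each block $B\in D$, choose two *representatives* in $\operatorname{ch}(B)\setminus(S\cup D)$, or all of this set if it is smaller. Let $W$ consist of $D$, the representatives, and those parents of blocks in $D$ that are not in $S$.

Let $F'$ be the union of all paths in $F-S$ with both ends in $W$, including one-node paths. Let $G_D$ be the subgraph of $G$ induced by $X$ and the vertices in $F'$.

**Lemma 11.** *$G-S$ is a block graph if and only if $G_D$ is.*

*Proof.* One direction holds because $G_D$ is an induced subgraph of $G-S$. Suppose that $G_D$ is a block graph. We add the missing vertices while keeping this property.

First take the components of $F-S$ that meet $D$. Each meets $F'$ in a subtree. Add their missing vertices in order of distance from $F'$. Let $v$ be the next vertex, and let $B$ follow it on its path to $F'$. The neighbours of $v$ in $H$ that are already present are exactly the present vertices of $B$.

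If $B\in D$, then $v\notin W$ is a child of $B$, so $B$ has two representatives $r,r'$. None of $v,r,r'$ carries a live token, so all three have the same neighbours in $X$. The present neighbourhood of $v$ thus consists of $r$, $r'$ and their common neighbours. This is a block of the present graph.

If $B\notin D$, then no vertex of $X$ sees $B$, so the present vertices of $B$ form a port. Also, $v$ has no neighbour in $X$. Otherwise its parent block would carry a live token, lie in $D$, and therefore equal $B$. In both cases Observation 1(b) lets us add $v$.

Now let $K$ be a component of $F-S$ disjoint from $D$, with vertex set $C$. We may assume that $C$ has a neighbour in $X$. Every such neighbour marks a block of $K$. The live tokens in $K$ have a single colour, which must be of the form $(a,z)$. So $a$ is the only neighbour of $C$ in $X$, and it suffices to show that $N=N(a)\cap C$ is a port of $H[C]$.

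All nodes of $K$ marked by $a$ lie in $F_z$. Hence $N\subseteq C'=C\cap V_z$. The graph $H[C']$ is connected and $z$ is tame for $a$, so $N$ is a port of $H[C']$. If $|N|=1$ we are done.

Otherwise $N=B\cap C'$ for a block $B$ in $K$ that $a$ sees. Both $B$ and its parent, if any, are marked by $a$. So $B$ lies in $F_z$, and its parent lies in $F_z$ or in $S$. It follows that $N=B\setminus S$, which is a port of $H[C]$. ∎

### 6.3 Verifying the certificate

**Lemma 12.** *Given $S$ and a guard $D$, both of size $O(k)$, the statement that $G_D$ is a block graph has a cheap test.*

*Proof.* Call a node of $F'$ *key* if it lies in $W$ or has degree at least three in $F'$. All leaves of $F'$ lie in $W$. So $F'$ consists of $O(k)$ key nodes and $O(k)$ internally disjoint paths between them. Let $U$ be the set of vertices in $F'$ at distance at most two from a key node. Then $|U|=O(k)$.

Consider the vertices outside $U$ on one of these paths. They have no neighbours in $X$, since their parent blocks are not in $D$. If there are any, they form a path of degree-two vertices in $G_D$ between two nonadjacent vertices of $U$. Replace this path by a single *connector* vertex, and let $\Gamma$ be the graph obtained after all replacements. It has $O(k)$ vertices. By Observation 1(c), it is a block graph exactly when $G_D$ is.

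The verifier can compute $U$ and the blocks of $\Gamma-X$ with $\tilde O(k)$ steps and reads. We store the depth and preorder number of each node, its ancestors at distances $1,2,4,\dots$, and the interval $\operatorname{ch}(B)$ for each block. Ancestor and lowest common ancestor queries then take $O(\log k)$ reads.

The verifier finds the representatives by skipping over $S\cup D$. It sorts $W\cup(S\cap V(H))$ in preorder and adds the lowest common ancestors of consecutive nodes in the same tree. This gives the subforest spanned by these nodes, with each connecting path stored by its ends. Deleting $S$ and pruning everything that does not lie between nodes of $W$ gives $F'$ in the same form. Ancestor queries supply the nodes near the ends of each path.

Next the verifier guesses a block graph $\Gamma^*$ on $V(\Gamma)$ by guessing its block forest, which has size $O(k)$. It checks that $\Gamma^*=\Gamma$ in three parts.

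1. It compares the blocks of $\Gamma^*-X$ and $\Gamma-X$ directly, and checks that no block of $\Gamma^*$ contains both a connector and a vertex of $X$.
2. After the first check, every block of $\Gamma^*$ meets $U$ in at most one vertex or in a set $B\cap U$ for a block $B$ of $H$. Such a set is a union of at most two intervals of $U$. So the sets $N_{\Gamma^*}(a)\cap U$ for $a\in X$ are given by $O(k)$ intervals in total, and Lemma 8 checks them.
3. Lemma 9 checks that $\Gamma^*[X]=G[X]$.

A correct guess exists exactly when $\Gamma$ is a block graph. ∎

*Proof (of Theorem 1).* Apply Reduction Rules 1–4 exhaustively. The verifier guesses $S$ with $|S|\le\ell$ and a set $D$ within the size bound of Lemma 10.

It first checks that $S$ meets every pair, using Lemma 7 on the edgeless forest with node set $V(G)$. For each pair $\{a,w\}$ with $a\in A$, we place on $w$ two tokens of different colours owned by $a$. By Rule 1 each vertex owns at most $2k$ tokens. With $D_0=S$ and $D_1=\emptyset$, statement $(*)$ says precisely that $a\notin S$ implies $w\in S$.

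The verifier then checks that $D$ is a guard, by Lemmas 5 and 7, and that $G_D$ is a block graph, by Lemma 12. By Lemmas 10 and 11, it has a legal run exactly when a solution exists. All tests are cheap, so Lemma 6 applies with $q=\tilde O(kg)$, $w=\tilde O(g)$ and $\tau=\tilde O(k^{5/3})$. This gives the kernel for BGVD.

Given an FVS instance, subdivide every edge. The minimum size of a feedback vertex set is unchanged and the graph becomes triangle-free. We thus have an equivalent BGVD instance with the same parameter. By Lemma 6, its kernel is also an equivalent instance of FVS. ∎

*Proof (of the rest of Theorem 2).* Use the same verifier, but put the tables, tokens, switch lists and adjacency matrix of $G[A]$ in the advice. This takes $\tilde O(k^2)$ bits. The statements of Lemmas 7–9 can now be checked directly in time $\tilde O(k^2)$: traverse the forest, merge each switch list with $U$, and scan the matrix. No pages or flags are needed, so Lemma 6 gives a kernel with $\tilde O(k^2)$ vertices and edges.

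Finally, the subdivision above reduces FVS to BGVD without changing $k$. The compression lower bound for FVS [10] therefore applies to BGVD. ∎

## References

1. A. Agrawal, S. Kolay, D. Lokshtanov, S. Saurabh. A faster FPT algorithm and a smaller kernel for block graph vertex deletion. LATIN 2016. arXiv:1510.08154.
2. B. Bauwens, A. Makhlin, N. Vereshchagin, M. Zimand. Short lists with short programs in short time. CCC 2013. arXiv:1301.1547.
3. S. J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. *Inf. Process. Lett.* 18, 1984.
4. A. Björklund, T. Husfeldt, P. Kaski, M. Koivisto. Fourier meets Möbius: fast subset convolution. STOC 2007.
5. É. Bonnet, N. Brettell, O. Kwon, D. Marx. Parameterized vertex deletion problems for hereditary graph classes with a block property. WG 2016. arXiv:1603.05945.
6. C. Brand, H. Dell, T. Husfeldt. Extensor-coding. STOC 2018.
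7. S. A. Cook. Short propositional formulas represent nondeterministic computations. *Inf. Process. Lett.* 26, 1988.
8. M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh. *Parameterized Algorithms*. Springer, 2015.
9. M. Cygan, J. Nederlof, M. Pilipczuk, M. Pilipczuk, J. M. M. van Rooij, J. O. Wojtaszczyk. Solving connectivity problems parameterized by treewidth in single exponential time. FOCS 2011.
10. H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM* 61, 2014.
11. M. Dumas, A. Perez, M. Rocton, I. Todinca. Polynomial kernels for edge modification problems towards block and strictly chordal graphs. arXiv:2201.13140.
12. E. Eiben, T. Koana, M. Wahlström. Determinantal sieving. SODA 2024.
13. Y. Gurevich, S. Shelah. Nearly linear time. LNCS 363, 1989.
14. Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai. Batch codes and their applications. STOC 2004.
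15. Y. Iwata. Linear-time kernelization for feedback vertex set. ICALP 2017.
16. E. J. Kim, O. Kwon. A polynomial kernel for block graph deletion. IPEC 2015. arXiv:1506.08477.
17. M. Kundu, F. Panolan, S. Saurabh, J. Xue, M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.
18. J. M. Lewis, M. Yannakakis. The node-deletion problem for hereditary properties is NP-complete. *J. Comput. Syst. Sci.* 20, 1980.
19. Z. Sheng, M. Xiao. A near-linear element-kernel for $d$-Hitting Set. arXiv:2609.06512, 2026.
20. A. Ta-Shma, C. Umans, D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. *Combinatorica* 27, 2007.
21. S. Thomassé. A $4k^2$ kernel for feedback vertex set. *ACM Trans. Algorithms* 6, 2010.
22. D. Tsur. Subexponential parameterized algorithms for graph modification problems. arXiv:2612.04656, 2026.
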